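# Minimax Estimation of the Wasserstein Distance between Smooth Densities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, the minimax rate for estimating the squared 2-Wasserstein distance between two positive $s$-Hölder densities on the $d$-dimensional torus, for every $s>0$ and $d\ge1$. The rate has four regimes. Two are the parametric and quadratic regimes familiar from functional estimation. The third comes from the cubic term of the transport cost, and the fourth from the difficulty of aligning the fine-scale features of the two densities. The rate improves on the known bound for plugin estimators by a power of the sample size whenever that bound is not parametric. We also find exactly when uniformly efficient inference is possible.

## 1. Introduction

The squared 2-Wasserstein distance between densities $p,q$ on the flat torus $\mathbb T^d$ is
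$$F(p,q)=W_2^2(p,q)=\inf_{\pi\in\Pi(p,q)}\int d_{\mathbb T^d}^2(x,y)\,d\pi(x,y),$$
where $\Pi(p,q)$ is the set of couplings. We study its estimation from independent i.i.d. samples $X_1,\dots,X_n\sim p$ and $Y_1,\dots,Y_m\sim q$, with $n\le m$. Both densities belong to
$$\mathcal C=\Big\{p:\ \textstyle\int p=1,\ \ \|p\|_{C^s(\mathbb T^d)}\le M,\ \ p\ge1/\gamma\Big\},\qquad s>0,\quad M,\gamma>1 .$$

Manole, Balakrishnan, Niles-Weed and Wasserman (2024), hereafter MBNW, analyze plugin estimators in this model, with smoothness index $\alpha=s+1$. Their Theorem 18 has two parts. The first attains the minimax rate for the transport map. The second bounds the error of the plugin estimator of $F$, for noninteger $s$, by
$$n^{-1/2}+n^{-\frac{2(s+1)}{2s+d}}. \tag{1}$$
Their Theorem 22 gives a central limit theorem centered at $F$ when $d<2s+4$. To our knowledge, these are still the best guarantees for $F$ in this model, and the minimax rate for $d>2s+4$ was unknown.

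**Our Contributions.**

(i) We prove that the minimax rate is $n^{-1/2}+r_n$, where
$$r_n=n^{-\kappa_2}+n^{-\kappa_3}+\frac1{(\log n)^{2s+2}}\Big(\frac{\log n}{n}\Big)^{\kappa_\infty}, \tag{2}$$
$$\kappa_2=\frac{4(s+1)}{4s+d},\qquad \kappa_3=\frac{9s+6}{6s+2d},\qquad \kappa_\infty=\frac{2(s+1)^2}{2s+d}.$$
This holds for all $s>0$ and $d\ge1$, with no logarithmic gap (Theorem 1). Each of the three exponents is strictly larger than $2(s+1)/(2s+d)$.

(ii) We show that uniformly efficient estimation is possible if and only if $r_n=o(n^{-1/2})$ (Theorem 7). For $s\ge1$, this extends the central limit theorem from $d<2s+4$ to $d<4s+8$.

(iii) Our main tool is a stability bound for all derivatives of $F$ along perturbations of bounded frequency (Proposition 2).

**Related Work.** Without smoothness, the minimax rate for $F$ is $n^{-2/d}$ up to logarithms when $d\ge5$ (Chizat et al., 2020; Manole and Niles-Weed, 2024). See also Niles-Weed and Rigollet (2022), and Kato and Wang (2026) for separated distributions. For $W_1$ between smooth densities, Liang (2019) showed that plugin estimation is optimal up to logarithms. Balakrishnan and Manole (2025) extend the stability bounds of MBNW and use them to estimate maps on Euclidean domains.

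Several of our methods are borrowed. Correcting a pilot estimator by unbiased estimates of Taylor terms goes back to Bickel and Ritov (1988), Birgé and Massart (1995) and Laurent (1996). Discarding high-variance parts of the higher-order terms is an idea of Kerkyacharian and Picard (1996), developed by Tchetgen et al. (2008) and Robins et al. (2017). Our lower bounds use moment matching, as in Lepski, Nemirovski and Spokoiny (1999) and Cai and Low (2011). Linearizations of the Monge–Ampère equation appear in Loeper (2005), Manole et al. (2023) and González-Sanz, Mordant and Sheng (2026).

**Notation.** Put $L=\log n$. Constants depend only on $d,s,M,\gamma$, the sample size $n$ is large, and $o(\cdot)$ is uniform over $p,q\in\mathcal C$ and $m\ge n$. We write $z=(p,q)$, and $\langle\cdot,\cdot\rangle$ is the $L^2$ pairing, summed over components.

Frequencies $N$ are powers of two. Let $S_N$ be the Fourier multiplier $\chi(\xi/N)$, where $\chi$ is smooth and radial, equals $1$ on $\{|\xi|\le1/2\}$ and vanishes on $\{|\xi|\ge1\}$. Let $D_N=S_N-S_{N/2}$. A function has *degree at most $N$* if its spectrum lies in $\{|\xi|\le N\}$. For such $f$, the Bernstein inequalities give
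$$\|\nabla^kf(\cdot+iy)\|_r\le(CN)^ke^{CN|y|}\|f\|_r,\qquad \|f\|_\infty\le(CN)^{d/r}\|f\|_r\qquad(r\ge2). \tag{3}$$
For mean-zero $f$, put $V_f=\nabla\Delta^{-1}f$, so that $\operatorname{div}V_f=f$. For a mean-zero pair $w=(f,g)$, put
$$|w|_r=\|V_f\|_r+\|V_g\|_r,\qquad |w|_{\rm B}=\sum_N|D_Nw|_\infty\ \ge|w|_\infty .$$
If $p,q\in\mathcal C$, then $|D_Nz|_{\rm B}\lesssim N^{-1-s}$.

## 2. Background on Optimal Transport over the Torus

We use three known facts.

**Regularity** (Cordero-Erausquin, 1999; MBNW, Proposition 4 and Theorem 5). Let $p,q$ be bounded below and bounded in $C^t$, with $t>0$ not an integer. Then the mean-zero Kantorovich potentials $\Psi(z)=(\phi,\psi)$ are unique and bounded in $C^{t+2}$. The optimal map is $T=T(z)=\mathrm{id}-\nabla\phi/2$, and its inverse is $\mathrm{id}-\nabla\psi/2$. The matrix $H=\nabla T$ satisfies $\lambda^{-1}I\preceq H\preceq\lambda I$ for a constant $\lambda$, and
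$$q(T)\det H=p. \tag{4}$$
Conversely, a map of this form with $H\succ0$ that solves (4) is optimal.

**Stability** (MBNW, Theorem 6 and Propositions 13 and 17). If $\lambda^{-1}I\preceq H\preceq\lambda I$, then for any other pair $z'=(p',q')$,
$$0\le F(z')-F(z)-\langle\Psi(z),z'-z\rangle\le\lambda\big[W_2(p,p')+W_2(q,q')\big]^2. \tag{5}$$
When $p'=p$, the middle expression is at least $\lambda^{-1}W_2^2(q,q')$.

**Comparison** (Benamou and Brenier, 2000; Peyré, 2018). If $p,p'\ge c>0$ and $p-p'=\operatorname{div}W$, then
$$W_2^2(p,p')\le\|W\|_2^2/c. \tag{6}$$

## 3. Minimax Rates

**Theorem 1 (Minimax rate).** *For every $d\ge1$, $s>0$ and $M,\gamma>1$,*
$$\inf_U\sup_{p,q\in\mathcal C}\mathbb E|U-F(p,q)|\ \asymp\ \inf_U\sup_{p,q\in\mathcal C}\big(\mathbb E|U-F(p,q)|^2\big)^{1/2}\ \asymp\ n^{-1/2}+r_n,$$
*where the infima are over all estimators. The lower bound holds even if $q$ is known.*

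Each term dominates for some parameters. The table gives the exponents of $1/n$ for $d=20$.

| $s$ | $1/2$ | $1$ | $2$ | $4$ |
|---|---|---|---|---|
| Plugin bound (1) | $1/7$ | $2/11$ | $1/4$ | $5/14$ |
| Minimax rate | $\kappa_\infty=3/14$ | $\kappa_3=15/46$ | $\kappa_2=3/7$ | $1/2$ |

- The exponent $\kappa_2$ is the one suggested by the approximation of $F$ by a squared $\dot H^{-1}$ norm. It is the smallest of the three when $s\ge2$.
- We have $\kappa_3<\kappa_2$ exactly when $12s^2<(2-s)d$. In that case the quadratic rate is unattainable.
- We have $\kappa_\infty<\kappa_2$ exactly when $4s^2<(1-s)d$. Informally, oscillations of $p$ and $q$ at scale $h$ contribute about $h^{2+2s}$ to $F$, in a way that depends on whether $T$ aligns them. This cannot be learned once $h$ is well below the error in estimating $T$.
- As $s\downarrow0$, $\kappa_\infty$ tends to the nonsmooth exponent $2/d$.

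All proofs are in the appendices.

### 3.1. A Higher-Order Stability Bound

Let $\beta=(s\wedge1)/2$ and fix a large constant $M'$. Call a pair of densities *regular* if both are trigonometric polynomials, bounded below by $1/(2\gamma)$, with $C^\beta$ norm at most $M'$. A *perturbation* is a mean-zero pair of trigonometric polynomials.

At a regular pair $z_0=(p_0,q_0)$, set $A=p_0H^{-1}=q_0(T)\operatorname{adj}H$. For vector fields $W,W'\in L^2$, define
$$\mathcal E_A(W,W')=\int A\nabla u\cdot\nabla u',\qquad \operatorname{div}(A\nabla u)=\operatorname{div}W,\quad \operatorname{div}(A\nabla u')=\operatorname{div}W'.$$

**Proposition 2.** *Let $z_0$ be regular of degree at most $N$, where $N\ge2$. Along perturbations, the derivatives $F_k=D^kF(z_0)/k!$, $\Psi_{k-1}=D^{k-1}\Psi(z_0)/k!$ and $\dot T=DT(z_0)$ exist, and*
$$F_k(w_1,\dots,w_k)=\langle w_1,\Psi_{k-1}(w_2,\dots,w_k)\rangle .$$

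*(i) If $w$ has degree at most $N$ and $|w|_\infty\le c/(N\log^2N)$, then $F(z_0+w)=\sum_{k\ge0}F_k(w,\dots,w)$, and*
$$\|T(z_0+w)-T\|_\infty\lesssim|w|_\infty\log N,\qquad \|T(z_0+w)-T-\dot Tw\|_\infty\lesssim|w|_\infty^2N\log^4N .$$

*(ii) If $k\ge2$ and $w_2,\dots,w_k$ have degree at most $N$, then*
$$\|\nabla\Psi_{k-1}(w_2,\dots,w_k)\|_2\le(C\log^2N)^k\,N^{k-2}\prod_{j\ge2}|w_j|_\infty .$$
*For $k=2,3$, the left side is also at most $CN^{k-2}\prod_{j\ge2}|w_j|_4$.*

*(iii) For every perturbation $w=(f,g)$,*
$$\|\dot Tw\|_2\lesssim|w|_2,\qquad\|\dot Tw\|_\infty\lesssim|w|_{\rm B},$$
*and $F_2(w,w)=\mathcal E_A(W,W)$ with $W=V_f-\operatorname{adj}(H)\,V_g\circ T$.*

The effect of removing high frequencies is controlled by (5), as in MBNW.

**Lemma 3.** *For $p,q\in\mathcal C$ and large $N$, we have $|F(S_Nz)-F(z)|\lesssim N^{-2-2s}$.*

### 3.2. Upper Bounds

Split each sample in half, discarding one observation if necessary. Choose
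$$N_0\asymp(n/L)^{\frac1{2s+d}},\qquad\delta=N_0^{-1-s},\qquad N_1\asymp\min\big\{n^{\frac2{4s+d}},\ \delta^{-1}L^{-5}\big\}.$$
The *pilot* $\hat z$ is $S_{N_0}$ applied to the empirical measures of the first halves. We call the second halves *fresh*, and write $Z$ for their pair of empirical measures. Appendix B.1 gives an event $\mathcal G$, determined by the pilot sample and of probability at least $1-n^{-3}$, on which $\hat z$ is regular. We write $\|\cdot\|_{\mathbb E}$ for the root mean square, conditional on the pilot sample.

Suppose $d\ge5$, and take the forms $F_k$ at $\hat z$. Put $\Pi_{N_0}=S_{N_0}$, and $\Pi_N=D_N$ for $N>N_0$. Decompose
$$S_{N_1}z-\hat z=\sum_{N_0\le N\le N_1}w_N,\qquad w_{N_0}=S_{N_0}z-\hat z,\qquad w_N=D_Nz\quad(N>N_0).$$
The signal and noise levels of block $N$ are
$$a_N=N^{-1-s},\qquad\sigma_N=n^{-1/2}N^{d/2-1}.$$
For a tuple $\nu=(\nu_1,\dots,\nu_k)$ of frequencies in $[N_0,N_1]$ with maximum $\nu_*$, define
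$$\mathsf b(\nu)=\nu_*^{k-2}\prod_ja_{\nu_j},\qquad \mathsf v(\nu)=\nu_*^{k-2-d/2}\prod_j\sigma_{\nu_j}.$$
These measure the cost of omitting the corresponding Taylor term and the cost of estimating it.

For each $k$, divide the fresh data into $k$ groups of nearly equal size, with empirical pairs $Z^{(1)},\dots,Z^{(k)}$. The statistic $\hat w_N^{(j)}=w_N+\Pi_N(Z^{(j)}-z)$ depends only on the data and is unbiased for $w_N$. Define
$$U_1=F(\hat z)+\langle\Psi(\hat z),S_{N_1}Z-\hat z\rangle+\sum_{k=2}^{\lceil L\rceil}\ \sum_{\nu:\ \mathsf v(\nu)\le\mathsf b(\nu)}F_k\big(\hat w^{(1)}_{\nu_1},\dots,\hat w^{(k)}_{\nu_k}\big).$$

**Proposition 4.** *If $d\ge5$, then on $\mathcal G$,*
$$\big\|U_1-F(S_{N_1}z)-\langle\Psi(z),Z-z\rangle\big\|_{\mathbb E}\lesssim r_n+o(n^{-1/2}).$$

With Lemma 3, this suffices when $\kappa_2\le\kappa_\infty$. Otherwise it is off by at most a power of $L$, which a further correction removes.

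**Proposition 5.** *Suppose $d\ge5$ and $\kappa_\infty<\kappa_2$. There are a frequency $N_2\asymp L/\delta$ and an estimator $U_2$ such that, on $\mathcal G$,*
$$\big\|U_2-F(S_{N_2}z)+F(S_{N_1}z)\big\|_{\mathbb E}\lesssim r_n+o(n^{-1/2}).$$

### 3.3. Lower Bounds

**Proposition 6.** *The minimax absolute error with $q$ known is $\gtrsim n^{-1/2}$. It is also $\gtrsim$ each term of (2) whose exponent $\kappa$ is at most $1/2$. The latter bounds hold over subfamilies on which $F=o(1)$.*

## 4. Efficient Statistical Inference

Let $\Lambda_{nm}=\int\phi\,d(P_n-P)+\int\psi\,d(Q_m-Q)$, where $P,Q$ have densities $p,q$ and $P_n,Q_m$ are the empirical measures.

**Theorem 7 (Efficient inference).** *There is an estimator $U$ with*
$$\sup_{p,q\in\mathcal C}\mathbb E\big|U-F(p,q)-\Lambda_{nm}\big|^2=o(1/n)$$
*if and only if*
$$d<4s+8,\qquad d<6s+6,\qquad\text{and}\qquad d\le4s^2+6s+4 .$$
*In that case, for fixed $p,q\in\mathcal C$ and $n/(n+m)\to\rho$,*
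$$\sqrt{\tfrac{nm}{n+m}}\,\big(U-F(p,q)\big)\rightsquigarrow N\big(0,\ (1-\rho)\operatorname{Var}\phi(X_1)+\rho\operatorname{Var}\psi(Y_1)\big).$$

The limiting variance is the efficiency bound of MBNW (Theorem 24). It is consistently estimated by the empirical variances of the pilot potentials, which gives confidence intervals when $p\ne q$.

## 5. Discussion

Theorem 1 settles the rate for $F$ in the periodic Hölder model. Our estimator requires $s$, $M$ and $\gamma$, and we make no claim about adaptation or computational cost. The upper bounds use regularity theory on the torus, and we have not extended them to domains with boundary.

## Appendix A. Proofs of Stability Bounds

We use the standard Schauder and $L^r$ estimates for elliptic equations with $C^\beta$ coefficients, in divergence form (Giaquinta and Martinazzi, 2012, Chapters 5 and 7) and nondivergence form (Gilbarg and Trudinger, 2001, Chapters 6 and 9).

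Given $N$, let $\|v\|_*=\|v\|_\infty+N^{-\beta}[v]_\beta$, where $[\cdot]_\beta$ is the Hölder seminorm. This is an algebra norm. A bounded $O(N)$-Lipschitz function has $\|v\|_*\lesssim1$.

### A.1. An Elliptic Estimate

**Lemma 8.** *Let $A$ be uniformly elliptic and bounded in $C^\beta$, and let $\operatorname{div}(A\nabla u)=\operatorname{div}W$ on $\mathbb T^d$. Then for every $x_0$,*
$$|\nabla u(x_0)|\lesssim\|W\|_*+\sum_{j=1}^{\log_2N}\ \sup_{B(x_0,2^{-j})}|W| .$$
*Moreover, $\|\nabla u\|_*\lesssim\|W\|_*\log N$.*

*Proof.* Let $J=\log_2N$. Use a Lipschitz partition of unity to write $W=\sum_{j=0}^JW_j$, where

- $W_j$ is supported in $B(x_0,2^{-j})$ for $j\ge1$;
- $W_j$ vanishes on $B(x_0,2^{-j-2})$ for $j<J$;
- $\|W_J\|_*\lesssim\|W\|_*$.

Let $u_j$ solve the equation with source $W_j$. The energy estimate gives $\|\nabla u_j\|_2\lesssim2^{-jd/2}\|W_j\|_\infty$. The rescaled interior Schauder estimate on $B(x_0,2^{-j-2})$ then gives $|\nabla u_j(x_0)|\lesssim\|W_j\|_\infty$ for $j<J$, and $|\nabla u_J(x_0)|\lesssim\|W\|_*$. Summing proves the first claim. The second follows from the first and the global estimate $[\nabla u]_\beta\lesssim\|W\|_{C^\beta}\le N^\beta\|W\|_*$. ∎

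### A.2. Proof of Proposition 2

**Step 1: The equation.** Consider complex mean-zero functions $u\in C^{2+\beta}$ and $y\in C^\beta$, with norms
$$\|u\|_X=N\|\nabla u\|_*+\|\nabla^2u\|_*,\qquad \|y\|_Y=\|y\|_*+N\inf\{\|W\|_*:\operatorname{div}W=y\}.$$
For a complex perturbation $w=(f,g)$ of degree at most $N$, put $q=q_0+g$ and
$$\mathcal M(u,w)=q(T+\nabla u)\det(H+\nabla^2u)-(p_0+f).$$
This map is holomorphic, since $q$ is a trigonometric polynomial, and $\mathcal M(0,0)=0$.

The adjugate of a Hessian is divergence free. Hence, with $T_t=T+t\nabla u$,
$$\partial_t\big[q(T_t)\det\nabla T_t\big]=\operatorname{div}\big[q(T_t)\operatorname{adj}(\nabla T_t)\nabla u\big],\qquad g(T)\det H=\operatorname{div}\big[\operatorname{adj}(H)V_g\circ T\big].$$
These identities extend from smooth $u$ by approximation, and give
$$\mathcal M(u,w)=\operatorname{div}\Big[\int_0^1q(T_t)\operatorname{adj}(\nabla T_t)\nabla u\,dt+\operatorname{adj}(H)V_g\circ T-V_f\Big]. \tag{7}$$

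Suppose $\|u\|_X\le1$ and $N|w|_\infty\le1$. Then $|\operatorname{Im}T_t|\le1/N$, so by (3) the function $q(T_t)$ is bounded and $O(N)$-Lipschitz. Thus $\|\mathcal M\|_*\lesssim1$, and the bracket in (7) has $*$-norm $O(1/N)$. Therefore $\|\mathcal M(u,w)\|_Y\lesssim1$.

**Step 2: The linearization.** The operator $\mathcal L=D_u\mathcal M(0,0)$ is
$$\mathcal Lu=\operatorname{div}(A\nabla u)=A:\nabla^2u+b\cdot\nabla u,\qquad b=\det H\;\nabla q_0(T),\quad\|b\|_*\lesssim N. \tag{8}$$
If $\mathcal Lu=y$, Lemma 8 gives $N\|\nabla u\|_*\lesssim\|y\|_Y\log N$. Apply the interior Schauder estimate to $A:\nabla^2u=y-b\cdot\nabla u$ on balls of radius $1/N$. It gives $\|\nabla^2u\|_*\lesssim\|y\|_*+N\|\nabla u\|_*$. Hence $\|\mathcal L^{-1}\|_{Y\to X}\lesssim\log N$.

**Step 3: Holomorphic extension.** By Step 1 and Cauchy's estimates, whenever $\|u\|_X$ and $N|w|_\infty$ are at most $\epsilon\le1/4$,
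$$\|\mathcal M(0,w)\|_Y\lesssim N|w|_\infty,\qquad\|D_u\mathcal M(u,w)-\mathcal L\|_{X\to Y}\lesssim\epsilon .$$
Choose $c_1$ small, then $c$ small, and put $R=c/(N\log^2N)$. For $|w|_\infty<2R$, the map $u\mapsto u-\mathcal L^{-1}\mathcal M(u,w)$ is a $\frac12$-contraction of the $X$-ball of radius $c_1/\log N$. Its fixed point $u(w)$ is holomorphic in $w$, real for real $w$, and satisfies $\|u(w)\|_X\lesssim N|w|_\infty\log N$.

For real $w$, the pair $z_0+w$ is positive and $H+\nabla^2u\succ0$. So $T+\nabla u(w)$ is the optimal map, and its potential is $\phi-2u(w)$. Exchanging the two densities gives the same conclusion for $\psi$. Thus $\Psi$ extends holomorphically to $\{|w|_\infty<2R\}$, where
$$\|\nabla\Psi(z_0+w)-\nabla\Psi(z_0)\|_\infty\lesssim1/N .$$
The function $F(z_0+w)=\int\sum_i(T_i+\partial_iu-x_i)^2(p_0+f)$ extends as well. By (5) and (6), its gradient at real points is $\Psi$. This proves the formula for $F_k$ and, with Cauchy's estimate, part (i).

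Next apply Cauchy's formula to $\nabla\Psi(z_0+\sum_{j\ge2}t_jw_j)$ on the polydisc $|t_j|\le R/((k-1)|w_j|_\infty)$. Since $(k-1)^{k-1}/k!\le e^k$, this gives the first bound of (ii).

**Step 4: Low orders.** Write $u(tw)=tu_1+t^2u_2+\cdots$. By (7), $\mathcal Lu_1=\operatorname{div}W$ with $W$ as in (iii). The $L^r$ estimates and (8) give, for $r=2,4$,
$$\|\nabla u_1\|_r\lesssim|w|_r,\qquad\|\nabla^2u_1\|_r\lesssim N|w|_r .$$
Also by (7), $-\mathcal Lu_2$ is the divergence of
$$\Big[g(T)\operatorname{adj}H+\tfrac12\big(\nabla q_0(T)\cdot\nabla u_1\big)\operatorname{adj}H+\tfrac12q_0(T)\,D\!\operatorname{adj}(H)[\nabla^2u_1]\Big]\nabla u_1 .$$
The square bracket has $L^4$ norm $O(N|w|_4)$, so $\|\nabla u_2\|_2\lesssim N|w|_4^2$. Polarization and the symmetric argument for $\psi$ complete (ii).

**Step 5: Part (iii).** We have $\dot Tw=\nabla u_1$, so the $L^2$ bound is proved. The derivative of $\phi$ is $-2u_1$. Differentiating $\phi(x)+\psi(T(x))=|x-T(x)|^2+\text{const}$ shows that the derivative of $\psi$ is $2u_1\circ T^{-1}$, up to a constant. Hence
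$$F_2(w,w)=-\int u_1\big(f-g(T)\det H\big)=\int A\nabla u_1\cdot\nabla u_1 .$$

For the uniform bound, the same relation between the two derivatives lets us exchange the densities. By linearity, it therefore suffices to treat $w=(f,0)$ with spectrum in $\{N/4\le|\xi|\le N\}$, for an arbitrary $N$.

Fix $x_0$ and solve the constant-coefficient equation $A(x_0):\nabla^2u_0=f$. The field $\nabla u_0$ is obtained from $V_f$ by a smooth multiplier on that annulus, so $\|\nabla u_0\|_*\lesssim|w|_\infty$. Moreover,
$$\mathcal L(u_1-u_0)=\operatorname{div}\big[(A(x_0)-A)\nabla u_0\big].$$
The source has $*$-norm $O(|w|_\infty)$, and is $O(2^{-j\beta}|w|_\infty)$ on $B(x_0,2^{-j})$. Lemma 8, which makes no assumption on the degree of $z_0$, gives $|\nabla u_1(x_0)|\lesssim|w|_\infty$. ∎

### A.3. Proof of Lemma 3

By (5) and (6),
$$F(S_Nz)-F(z)=\big\langle(I-S_{N/2})\Psi(z),\,S_Nz-z\big\rangle+O(N^{-2-2s}),$$
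and $\|S_Nz-z\|_\infty\lesssim N^{-s}$. It remains to show that $\|(I-S_{N/2})\Psi\|_2\lesssim N^{-2-s}$. For noninteger $s$, this follows from $\Psi\in C^{s+2}$.

For integer $s$, we may assume by approximation that $p,q$ are smooth. The potential $\phi$ is bounded in $C^{s+3/2}$. Differentiating the logarithm of (4) $s$ times shows that $H^{-1}:\nabla^2\partial^s\phi$ is bounded, for every derivative $\partial^s$ of order $s$. The $W^{2,2}$ estimate bounds $\phi$ in $W^{s+2,2}$, and the same holds for $\psi$. ∎

## Appendix B. Proofs of Upper Bounds

We repeatedly use the following consequence of $p,q\le M$. If $Z'$ is the empirical pair of a group with $\gtrsim n/k$ observations from each sample, then
$$\mathbb E\langle h,Z'-z\rangle^2\lesssim(k/n)\|h\|_2^2. \tag{9}$$

### B.1. The Pilot

For $N\lesssim N_0$, the kernel of $\nabla\Delta^{-1}D_NS_{N_0}$ has $L^2$ norm $O(N^{d/2-1})$ and supremum $O(N^{d-1})$. Apply Bernstein's tail inequality on a grid of $O(N^d)$ points, and note that $N^dL\lesssim n$. With probability at least $1-n^{-3}$,
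$$|D_N(\hat z-S_{N_0}z)|_\infty\lesssim(LN^{d-2}/n)^{1/2}\qquad\text{for all }N.$$
This is the event $\mathcal G$. On it, $\|\hat z-S_{N_0}z\|_{C^\beta}\lesssim N_0^{\beta-s}$, so $\hat z$ is regular. If $d\ge3$, then also
$$|w_N|_{\rm B}\lesssim a_N\le\delta,\qquad a_N\lesssim\sqrt L\,\sigma_N\quad(N\ge N_0),\qquad\sigma_{N_0}\lesssim\delta. \tag{10}$$

The pairs of densities bounded below by $1/(2\gamma)$ and bounded by $M'$ in $C^\beta$ form a compact set in the uniform norm. On this set $\Psi$ is continuous, by the Arzelà–Ascoli theorem, (4) and uniqueness. Therefore, on $\mathcal G$,
$$\|\Psi(\hat z)-\Psi(z)\|_\infty+\|S_{N_1}\Psi(\hat z)-\Psi(z)\|_\infty=o(1). \tag{11}$$

### B.2. Proof of Proposition 4

We have $|S_{N_1}z-\hat z|_\infty\lesssim\delta$ and $N_1\delta\lesssim L^{-5}$. By Proposition 2, the Taylor series at $\hat z$ converges to $F(S_{N_1}z)$, and its terms of order $k>\lceil L\rceil$ sum to $O(n^{-2})$. By (9) and (11), the noise in the linear term of $U_1$ is $\langle\Psi(z),Z-z\rangle$, up to an error $o(n^{-1/2})$.

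Let $\Gamma_k=C$ for $k\le3$ and $\Gamma_k=(CL^3)^k$ for $k\ge4$, where $C$ may increase from line to line. There are at most $(CL)^k$ tuples of length $k$.

**Step 1: A single tuple.** Apply Proposition 2(ii) with $N=\nu_*$. By (10), an omitted tuple contributes at most $\Gamma_k\mathsf b(\nu)$.

For a retained tuple, put $\varepsilon_j=\Pi_{\nu_j}(Z^{(j)}-z)$. The error is a sum over nonempty sets $S\subseteq\{1,\dots,k\}$ of terms $E_S$, in which slot $j$ of $F_k$ holds $\varepsilon_j$ if $j\in S$ and $w_{\nu_j}$ otherwise. Choose $i\in S$ with $\nu_i$ maximal. Conditioning on the other slots and using (9),
$$\mathbb EE_S^2\lesssim(k/n)\,\omega^2\;\mathbb E\|\nabla\Psi_{k-1}(\text{other slots})\|_2^2,$$
where $\omega=1/\nu_i$ if $\nu_i>N_0$, and $\omega=1$ otherwise.

By independence and multilinearity, the last expectation depends only on the covariances of the $\varepsilon_j$. We may therefore replace them by independent centered Gaussian perturbations $G_j$ with the same covariances. By (9), the vector fields defining $|G_j|_r$ have variance $O(k\sigma_{\nu_j}^2)$ at every point. Thus $\mathbb E|G_j|_r^2\lesssim rk\sigma_{\nu_j}^2$. Taking $r=4$, and then $r\asymp L$ in (3), gives
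$$\mathbb E|G_j|_4^2\lesssim k\sigma_{\nu_j}^2,\qquad\mathbb E|G_j|_\infty^2\lesssim L^2\sigma_{\nu_j}^2 .$$
Proposition 2(ii) now yields
$$\|E_S\|_{\mathbb E}\le\Gamma_{k,S}\;n^{-1/2}\omega\,\nu_*^{k-2}\prod_{j\in S\setminus\{i\}}\sigma_{\nu_j}\prod_{j\notin S}a_{\nu_j},$$
where $\Gamma_{k,S}=C$ for $k\le3$, and $\Gamma_{k,S}=(CL^2)^kL^{|S|}$ for $k\ge4$. There are three cases.

(a) *$\nu_i=N_0$ or $|S|=1$.* Every factor in the two products is $O(\delta)$, so the bound is at most $\Gamma_kn^{-1/2}\delta(N_1\delta)^{k-2}$. Summed over $k$, $\nu$ and $S$, these terms give $O(L^8\delta n^{-1/2})=o(n^{-1/2})$.

(b) *$\nu_i>N_0$, $k=3$ and $|S|=2$.* The bound is $\lesssim(N_1\delta)\,n^{-1}N_1^{d/2-2}\lesssim L^{-5}n^{-\kappa_2}$. There are $O(L^3)$ such terms.

(c) *$\nu_i>N_0$, and either $|S|=k$ or $k\ge4$.* We claim that the bound is at most $\Gamma_k\mathsf v(\nu)$. Note that $n^{-1/2}\omega=\nu_i^{-d/2}\sigma_{\nu_i}$. If $\nu_i=\nu_*$, the claim follows by using $a_N\lesssim\sqrt L\sigma_N$ in the slots outside $S$. Otherwise some slot outside $S$ has frequency $\nu_*$, and in that slot we use instead
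$$\nu_i^{-d/2}a_{\nu_*}\le N_0^{-d/2-s}\nu_*^{-1}\lesssim\sqrt L\,\nu_*^{-d/2}\sigma_{\nu_*}.$$

It remains to bound $\sum_k\Gamma_k\sum_\nu\min\{\mathsf b(\nu),\mathsf v(\nu)\}$.

**Step 2: Order two.** Since $d\ge5$, summing geometric series gives
$$\sum_\nu\mathsf v(\nu)\lesssim n^{-1}N_1^{d/2-2}\lesssim n^{-\kappa_2}.$$

**Step 3: Order three.** At $\nu=(N,N,N)$, we have $\mathsf b=N^{-2-3s}$ and $\mathsf v=n^{-3/2}N^{d-2}$. Both equal $n^{-\kappa_3}$ at $N_c=n^{3/(6s+2d)}$. The sum of $\mathsf v$ over tuples with $\nu_*\le N_c$ is $O(n^{-\kappa_3})$.

For the other tuples, use $\min\{\mathsf b,\mathsf v\}\le\mathsf b^\theta\mathsf v^{1-\theta}$, where $(1-\theta)(d-2)=\theta(2+5s/2)$. Then $a_N^\theta\sigma_N^{1-\theta}$ is proportional to $N^{\theta s/4}$. The sum over tuples with $\nu_*=N$ is therefore bounded by a constant times its term at $(N,N,N)$, which is $n^{-\kappa_3}(N/N_c)^{-\theta s/2}$. Summing over $N>N_c$ gives $O(n^{-\kappa_3})$.

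**Step 4: Higher orders.** Put
$$x_2=\frac2{4s+d},\qquad x_\infty=\frac{1+s}{2s+d},\qquad\theta=\frac{d-2}{d+2s}.$$
Then $a_N^\theta\sigma_N^{1-\theta}=n^{-x_\infty}\le\delta$ for every $N$. Hence
$$\mathsf b^\theta\mathsf v^{1-\theta}\le(N_1\delta)^{k-4}\,G(\nu_*),\qquad G(N)=\delta^4N^{2-dx_\infty}.$$
Since $G$ is monotone and $N_1\delta\lesssim L^{-5}$, all orders $k\ge4$ together contribute $O\big(L^{16}\max\{G(N_0),G(N_1)\}\big)$.

Up to powers of $L$, $G(N_0)=n^{-E_0}$, where
$$E_0=\frac{(3+5s)d+4s+8s^2}{(d+2s)^2}=\kappa_3+\frac{sd^2+(2s+10s^2)d+12s^3}{2(d+3s)(d+2s)^2}>\kappa_3 .$$
Likewise $G(N_1)=n^{-E_1}$, where, with $x=x_2\wedge x_\infty$,
$$E_1=4x_\infty-2x+dx_\infty x=(\kappa_2\wedge\kappa_\infty)+2(x_\infty-x)+(d+4s)x_\infty(x_2-x).$$
If $\kappa_2\ne\kappa_\infty$, then $E_1>\kappa_2\wedge\kappa_\infty$. If $\kappa_2=\kappa_\infty$, then $(1-s)d=4s^2$, and $d\ge5$ forces $s>1/2$. This gives $12s^2<(2-s)d$, so
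$$\kappa_2=\kappa_\infty\ \Longrightarrow\ \kappa_3<\kappa_2. \tag{12}$$
In every case, the contribution of the orders $k\ge4$ is $o(r_n)$. ∎

### B.3. Proof of Proposition 5

Here $s<1$, $x_\infty<x_2$ and $N_1\asymp\delta^{-1}L^{-5}$. We write $\preccurlyeq$ for an inequality that holds up to a power of $L$. Let $\eta\in(0,1)$ be a small constant, chosen at the end. The constants $C$ in exponents below do not depend on $\eta$. Take
$$\frac{\eta L}{2\delta}<N_2\le\frac{\eta L}\delta,\qquad N'\asymp N_1L^{-25},\qquad N''\asymp N_0^{1+s/2}.$$
Then $N_0<N''<N'$, and $N_2^{-2-2s}$ has the order of the last term of (2).

**Step 1: Reduction to a quadratic form.** Put $z'=S_{N'}z$ and $v_j=S_{N_j}z-z'$ for $j=1,2$. Then $|v_j|_\infty\preccurlyeq\delta^{1+s}$. Let $F_2'$ be the second Taylor form at $z'$. Proposition 2 at $z'$, with $N=N_2$, gives
$$\big|F(S_{N_2}z)-F(S_{N_1}z)-\langle\Psi(z'),v_2-v_1\rangle-F_2'(v_2,v_2)+F_2'(v_1,v_1)\big|\preccurlyeq\delta^{2+3s}.$$

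Differentiate the logarithm of (4) once at $z'$, and apply the Schauder estimate with exponent $s$. Since $\|\nabla z'\|_{C^s}\lesssim N'$, this gives $\|\Psi(z')\|_{C^{3+s}}\lesssim N'$. The spectrum of $v_2-v_1$ lies in $\{|\xi|\ge N_1/2\}$, so
$$|\langle\Psi(z'),v_2-v_1\rangle|\lesssim N'N_1^{-3-2s}\lesssim N_2^{-2-2s}.$$
It therefore suffices to estimate $F_2'(v,v)$, for each $v=(f,g)\in\{v_1,v_2\}$, with error $O(\delta^{2+2s}n^{-c})+o(n^{-1/2})$ for some $c>0$. The difference of the two estimates will be $U_2$.

**Step 2: Approximating the map.** Let $(T',H',A')$ and $(\hat T,\hat H,\hat A)$ belong to $z'$ and $\hat z$, and take $\dot T$ at $\hat z$. For $2^jN_0\le N''$, put $e_j=\dot Tw_{2^jN_0}$, and let $e=\sum_je_j$. By Proposition 2(iii) and (10),
$$\|e_j\|_\infty\lesssim2^{-j(1+s)}\delta. \tag{13}$$
Apply Proposition 2(i) at $\hat z$ with $N=N''$, and then at $S_{N''}z$ with $N=N'$. This gives
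$$\|T'-\hat T-e\|_\infty\preccurlyeq N''\delta^2+(N'')^{-1-s}\lesssim\delta N_0^{-s/2}.$$
In particular $\|T'-\hat T\|_\infty\lesssim\delta$. Both maps are bounded in $C^{1+\beta}$, so interpolation gives $\|H'-\hat H\|_\infty\lesssim n^{-c}$. Since $\|z'-\hat z\|_\infty\lesssim N_0^{-s}$, also $\|A'-\hat A\|_\infty\lesssim n^{-c}$.

The formula $\mathcal E_A(W,W)=\sup_u\int(2W\cdot\nabla u-A\nabla u\cdot\nabla u)$ shows that $\mathcal E_A$ is a bounded form on $L^2$ that is Lipschitz in $A\in L^\infty$. Also $\|\nabla V_g\|_\infty\preccurlyeq\delta^s$. Proposition 2(iii) therefore gives
$$F_2'(v,v)=\mathcal E_{\hat A}(\tilde W,\tilde W)+O(\delta^{2+2s}n^{-c}),\qquad\tilde W=V_f-\operatorname{adj}(\hat H)\,V_g(\hat T+e).$$

**Step 3: A polynomial approximation.** The function $\tau\mapsto V_g(\hat T+\sum_j\tau^{j+1}e_j)$ is entire. By (13) and (3), on $|\tau|\le2$ it is bounded by $e^{CN_2\delta}|v|_\infty\le n^{C_1\eta}|v|_\infty$. Let $K=\lceil(C_1+1)\eta L/\log2\rceil$. Its Taylor polynomial of degree $K$ then has error at most $n^{-\eta}|v|_\infty$ at $\tau=1$. We may thus replace $\tilde W$ by
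$$W=V_f-\operatorname{adj}(\hat H)\sum_{\mathbf j}\frac1{k!}\nabla^kV_g(\hat T)[e_{j_1},\dots,e_{j_k}].$$
The sum is over tuples $\mathbf j=(j_1,\dots,j_k)$ with $k\ge0$ and $\sum_i(j_i+1)\le K$. There are at most $2^K\le n^{C\eta}$ of them.

**Step 4: Estimation.** Divide the fresh data into $2(K+1)$ groups, each of size $\gtrsim n/L$. Form $\hat W$ from $W$ as follows. Replace $v$ by its empirical version from group $0$, and replace the factor $e_{j_i}$ in position $i$ by $\hat e_i=\dot T\hat w^{(i)}_{2^{j_i}N_0}$, computed from group $i$. Then $\mathbb E\hat W=W$. Form an independent version $\hat W'$ from the other $K+1$ groups. Our estimate is $\mathcal E_{\hat A}(\hat W,\hat W')$.

By Proposition 2(iii) and (3), $\|\dot T\Pi_N\varepsilon\|_\infty\lesssim N^{d/2-1}\|\varepsilon\|_2$ for mean-zero $\varepsilon$. Since $LN_0^{d-2}/n\asymp\delta^2$, (9) and (13) give $\sup_x\mathbb E|\hat e_i(x)|^2\le C2^{j_i(d-2)}\delta^2$. Hence, for every tuple,
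$$\frac{(CN_2)^{2k}}{(k!)^2}\prod_i\sup_x\mathbb E|\hat e_i(x)|^2\le e^{CN_2\delta}\,2^{Kd}\le n^{C\eta}. \tag{14}$$

Write $\hat W=W+\zeta_1+\zeta_2$, where $\zeta_1$ is the part linear in the noise of group $0$. The remainder $\zeta_2$ involves the true $g$ and is centered. For any fixed $h\in L^2$, we claim that
$$\begin{aligned}
\mathbb E\|\zeta_1\|_2^2&\le n^{C\eta-1}\delta^{2-d},&\qquad \mathbb E\langle\zeta_1,h\rangle^2&\le n^{C\eta-1}\delta^2\|h\|_2^2,\\
\|W\|_2^2+\mathbb E\|\zeta_2\|_2^2&\le n^{C\eta}\delta^{2+2s},&\mathbb E\langle\zeta_2,h\rangle^2&\le n^{C\eta-1}\delta^{2s}\|h\|_2^2 .
\end{aligned}$$
It suffices to treat one tuple at a time, and powers of $L$ are absorbed by $n^{C\eta}$. Each bound follows from independence, (14) and one further observation.

- First bound: the noise in $\nabla^kV_g$ has pointwise variance $\lesssim(L/n)(CN_2)^{2k}N_2^{d-2}$.
- Second bound: condition on the $\hat e_i$ and use (9). On the frequencies of $v$, the operator $\nabla^k\nabla\Delta^{-1}$ has $L^2$ norm $\lesssim(CN_2)^k/N'$.
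- Third bound: $\|\nabla^kV_g\|_\infty\le(CN_2)^k|v|_\infty$.
- Fourth bound: apply the Efron–Stein inequality over the $k$ groups. In each summand, use (9) and $\|\dot T\Pi_N\varepsilon\|_2\lesssim\|\varepsilon\|_2$. This replaces one factor of the product in (14) by $O(L/n)$, in place of a bound that is at least of order $\delta^2$.

Now expand $\mathcal E_{\hat A}(\hat W,\hat W')-\mathcal E_{\hat A}(W,W)$ and condition on one argument at a time. The term pairing $\zeta_1$ with $\zeta_1'$ has second moment at most $n^{C\eta-2}\delta^{4-d}$. Every other term pairs a centered field with an independent field covered by the third bound. Since $s<1$, its second moment is at most $n^{C\eta-1}\delta^{2+4s}$. The root mean square error is therefore at most
$$n^{C\eta}\big(n^{-1}\delta^{2-d/2}+n^{-1/2}\delta^{1+2s}\big).$$
Because $x_\infty<x_2$, the quantity $n^{-1}\delta^{2-d/2}$ is smaller than $\delta^{2+2s}$ by a power of $n$. Choosing $\eta$ small completes the proof. ∎

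### B.4. Upper Bounds in Theorems 1 and 7

We define an estimator $U^\circ$ in three cases.

- If $d\le4$, let $U^\circ=F(\hat z)+\langle\Psi(\hat z),Z-\hat z\rangle$. By (5) and (6), its conditional bias on $\mathcal G$ is $O(|z-\hat z|_2^2)=O(\delta^2+L^3/n)=o(n^{-1/2})$. Its noise is handled by (9) and (11).
- If $d\ge5$ and $\kappa_2\le\kappa_\infty$, let $U^\circ=U_1$. By (12), we have $N_1^{-2-2s}\lesssim r_n$.
- Otherwise, let $U^\circ=U_1+U_2$.

By Lemma 3 and Propositions 4 and 5, in each case we have on $\mathcal G$
$$\big\|U^\circ-F(z)-\langle\Psi(z),Z-z\rangle\big\|_{\mathbb E}\lesssim r_n+o(n^{-1/2}).$$

Set $U^\circ=0$ if $\hat z$ is not regular, and clip it to $[-d,d]$. Both $F$ and the oscillation of each potential are at most $d/4$, so $F(z)+\langle\Psi(z),Z-z\rangle\in[-d,d]$. Clipping therefore cannot increase the error, and $\mathcal G^c$ adds only $O(n^{-3})$ to its mean square.

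Finally, exchange the roles of the two halves and average the two estimates. The resulting estimator $U$ satisfies
$$\big(\mathbb E|U-F(z)-\Lambda_{nm}|^2\big)^{1/2}\lesssim r_n+o(n^{-1/2}).$$
Since $\mathbb E\Lambda_{nm}^2\lesssim1/n$, this proves the upper bound of Theorem 1. The three conditions of Theorem 7 are equivalent to $r_n=o(n^{-1/2})$, so it also proves their sufficiency. The limit law follows from the classical central limit theorem for $\Lambda_{nm}$. ∎

## Appendix C. Proofs of Lower Bounds

We use the method of two fuzzy hypotheses (Tsybakov, 2009, Section 2.7.4). Suppose that two priors induce laws of the data at total variation distance at most $1/2$. Suppose also that, with probability $1-o(1)$ under each prior, $F$ lies on opposite sides of an interval of length $\Delta$. Then the minimax absolute error is $\gtrsim\Delta$. In each construction $q$ is fixed, so only the $X_i$ are informative.

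### C.1. A Mixture Bound

Partition $\mathbb T^d$ into $\ell^{-d}$ cubes with centers $x_i$. On cube $i$, write $y=(x-x_i)/\ell$. Let $p_0\ge1/2$ be a density that is the same function of $y$ on each cube, and set
$$p_\theta(x)=p_0(x)+b_{\theta_i}(y),\qquad\int b_{\theta_i}=0,\qquad|b_{\theta_i}|\le t\le1/4 .$$
Draw the $\theta_i$ independently from a prior $\pi_0$ or $\pi_1$.

**Lemma 9.** *Suppose that $\mathbb E\,b_{\theta_1}^{\otimes r}$ is the same under both priors for every $r<k$. Put $\bar n=n\ell^d$ and $\Sigma=\sum_{r\ge k}(8\bar nt^2)^r/r!$. The total variation and Hellinger distances between the two laws of $X_1,\dots,X_n$ satisfy*
$$\mathrm{TV}\le2\ell^{-d}\sqrt\Sigma,\qquad\mathrm{Hel}^2\le4e^{\bar n}\ell^{-d}\,\Sigma .$$

*Proof.* The cube labels of the observations have the same law under both priors. Given the labels, different cubes are independent. In a cube with $N$ observations, the likelihood ratio with respect to $p_0$ is
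$$m_j=\mathbb E_{\pi_j}\prod_{l\le N}\big(1+b_\theta(y_l)/p_0(y_l)\big)\ge2^{-N}.$$
Products of $b_\theta/p_0$ over distinct subsets of observations are orthogonal under $p_0$. Hence
$$\|m_1-m_0\|_{L^2(p_0)}^2\le4\sum_{r\ge k}\binom Nr(2t)^{2r}.$$
The total variation in this cube is at most $\|m_1-m_0\|$, and the squared Hellinger distance is at most $2^N\|m_1-m_0\|^2$. Both are subadditive over cubes. It remains to use $\mathbb E\binom Nr\le\bar n^r/r!$ and $\mathbb E\,2^N\binom Nr\le e^{\bar n}(2\bar n)^r/r!$. ∎

### C.2. The Parametric, Quadratic and Cubic Terms

Take $q=p_0=1$. Let $\mu\ge0$ be a nonzero smooth function with compact support in $(0,2^{-d})$, and let $b_\theta(y)=\theta\mu'(|y|^d)$. For small $\theta$, the radial map
$$y\mapsto\big(|y|^d+\theta\mu(|y|^d)\big)^{1/d}\,y/|y|$$
pushes $1+b_\theta$ to $1$. It is a gradient with positive definite Jacobian, and it is the identity near the boundary of the cube. These maps therefore glue to the optimal map.

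Write $\varrho(r)=r^{1/d}$, and let $\omega_d$ be the volume of the unit ball. Then
$$F(p_\theta,1)=\ell^{d+2}\sum_i\Phi(\theta_i),\qquad \Phi(\theta)=\omega_d\int\big(\varrho(r+\theta\mu)-\varrho(r)\big)^2(1+\theta\mu')\,dr .$$
Expanding and integrating by parts gives
$$\Phi(\theta)=\omega_d\,\theta^2\!\int\varrho'^2\mu^2+\frac{\omega_d}3\,\theta^3\!\int\varrho'\varrho''\mu^3+O(\theta^4).$$
The quadratic coefficient is positive, and the cubic coefficient is nonzero for $d\ge2$.

For the parametric term, take $\ell=1$ and a small fixed $\theta_0$ with $\Phi'(\theta_0)\ne0$. Comparing $\theta_0$ with $\theta_0+cn^{-1/2}$ gives the bound $n^{-1/2}$.

For $k\in\{2,3\}$ with $\kappa_k\le1/2$, take $\ell\asymp n^{-k/(2ks+(k-1)d)}$ and $a=c_0\ell^s$. Use the following priors.

- For $k=2$, $\pi_0$ is the point mass at $0$, and $\pi_1$ is uniform on $\{-a,a\}$.
- For $k=3$, $\pi_1$ puts mass $1/3$ at $2a$ and $2/3$ at $-a$, and $\pi_0$ is its reflection.

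The moments of order below $k$ agree, and those of order $k$ differ by a nonzero multiple of $a^k$. For small $c_0$, all $p_\theta$ lie in $\mathcal C$.

The condition $\kappa_k\le1/2$ implies $d>2ks$, so $\bar n\le1$. Lemma 9 gives $\mathrm{Hel}^2\lesssim\ell^{-d}(\bar na^2)^k\lesssim c_0^{2k}$, which is small. The prior means of $F$ differ by an amount of order $\ell^2a^k$. Its prior standard deviations are $O(\ell^{2+d/2}a^2)=o(\ell^2a^k)$. The resulting lower bound is $\ell^{2+ks}\asymp n^{-\kappa_k}$.

### C.3. The Alignment Term

Assume $\kappa_\infty\le1/2$, that is, $d\ge4s^2+6s+4$. With $c_0$ small and $C_2$ large, set
$$\ell\asymp(L/n)^{\frac1{2s+d}},\qquad K=\lceil C_2L\rceil,\qquad\tau=c_0\ell^s/K,\qquad h=\tau\ell .$$

**Step 1: Construction.** Let $u\in C_c^\infty((-\frac12,\frac12)^d)$ equal $y_1$ on the central cube $[-\frac14,\frac14]^d$. Let $\Theta\in C_c^\infty((-\frac18,\frac18)^d)$ be nonzero. On cube $i$, define
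$$G(x)=\Theta(y)\cos\big(\pi(x-x_i)_1/h\big),\qquad q=p_0=1+c_0h^{2+s}\partial_1^2G,$$
$$b_\theta(y)=\det\big(I+\theta\nabla^2u(y)\big)-1,\qquad T_\theta(x)=x+\theta_i\ell\,\nabla u(y),$$
where $\theta_i\in\{0,\tau,\dots,K\tau\}$. The map $T_\theta$ is a diffeomorphism of each cube, so $\int b_\theta=0$. For small $c_0$, the densities $q$ and $p_\theta$ lie in $\mathcal C$.

Let $\pi_0$ put mass $2^{1-K}\binom Kj$ at $j\tau$ for even $j$, and let $\pi_1$ do the same for odd $j$. These priors have the same moments up to order $K-1$.

**Step 2: The priors are indistinguishable.** Since $b_\theta$ is a polynomial of degree at most $d$ in $\theta$, Lemma 9 applies with $k=\lfloor K/d\rfloor$ and $t\lesssim\ell^s$. We have $\bar nt^2\lesssim L$, so $\Sigma\le2^{-k}e^{CL}\le n^{-4}$ when $C_2$ is large. Hence $\mathrm{TV}\le2/n$.

**Step 3: The values of $F$ are separated.** On the central part of cube $i$, the map $T_\theta$ is translation by $\theta_i\ell$ in the first coordinate. Let $G_\theta$ be $G$ translated in this way in each cube. Then $T_\theta$ is the optimal map from $p_\theta$ to
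$$q_\theta=1+c_0h^{2+s}\partial_1^2G_\theta .$$
The oscillating part of $p_\theta$ integrates to zero on each cube, and the displacement is constant on its support. Therefore
$$F(p_\theta,q_\theta)=\ell^{d+2}\sum_i\theta_i^2\int|\nabla u|^2\det(I+\theta_i\nabla^2u)\,dy .$$
Each summand is a polynomial of degree at most $d+2<K$, so this quantity has the same mean under both priors. Its standard deviation is $O(\ell^{2+2s+d/2})$. This is $o(h^{2+2s})$ because $d>4s^2+4s$.

The second potential of the pair $(p_\theta,q_\theta)$ is affine on the image of each central cube. That image contains the supports of $G$ and $G_\theta$ in the cube. Since $q-q_\theta$ is a second derivative, the potential integrates to zero against it. Thus (5) gives
$$F(p_\theta,q)-F(p_\theta,q_\theta)\asymp W_2^2(q,q_\theta).$$

If $\theta_i=j\tau$, the translation is by $jh$. It multiplies the cosine by $(-1)^j$ and shifts the argument of $\Theta$ by $O(\ell^s)$.

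Under $\pi_0$, we therefore have $\|\partial_1(G-G_\theta)\|_\infty\lesssim\ell^s/h$. By (6),
$$W_2(q,q_\theta)\lesssim h^{1+s}\ell^s .$$

Under $\pi_1$, we have instead $\|\partial_1(G+G_\theta)\|_\infty\lesssim\ell^s/h$, while $\int|\partial_1G|^2\asymp h^{-2}$. The function $hG$ is $O(1)$-Lipschitz, so
$$W_2(q,q_\theta)\gtrsim\Big|\int hG\,(q-q_\theta)\Big|=c_0h^{3+s}\Big|\int\partial_1G\;\partial_1(G-G_\theta)\Big|\gtrsim h^{1+s}.$$

With probability $1-o(1)$, the values of $F(p_\theta,q)$ under the two priors are thus separated by an amount of order
$$h^{2+2s}\asymp L^{-2-2s}(L/n)^{\kappa_\infty}.$$
In the three nonparametric constructions, $\|p_\theta-q\|_\infty=o(1)$, so $F=o(1)$. This proves Proposition 6. ∎

### C.4. Lower Bounds in Theorems 1 and 7

A term of (2) whose exponent exceeds $1/2$ is $o(n^{-1/2})$. Proposition 6 therefore gives the lower bound of Theorem 1.

If a condition of Theorem 7 fails, some term of (2) is $\gtrsim n^{-1/2}$. By Proposition 6, every estimator then has error $\gtrsim n^{-1/2}$ on a family where $F=o(1)$. On that family, the Poincaré inequality gives
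$$n\,\mathbb E\Lambda_{nm}^2\lesssim\|\nabla\phi\|_2^2+\|\nabla\psi\|_2^2\lesssim F=o(1).$$
The expansion in Theorem 7 would make the error $o(n^{-1/2})$ on this family, which is a contradiction. ∎
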